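\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[bookmarks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\begin{document}

\title[Spectral rigidity of surfaces of revolution]{The spectral rigidity of smooth surfaces of revolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be a smooth rotation invariant metric on the two-sphere. This paper shows that every isospectral deformation of $g$ through such metrics is trivial. Nothing is assumed about the profile of $g$ or its closed geodesics. It also shows that $g$ is determined, among all smooth rotation invariant metrics, by its eigenvalues of weight $m$, for $m$ in any set with $\sum 1/m=\infty$, provided that the curvatures at the two poles differ or that $g$ is real analytic.
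\end{abstract}
\maketitle

\section{Introduction}

Let $\mathbb{S}^2$ be the two-sphere, with poles $N$ and $S$. A \emph{metric of revolution} is a $C^\infty$ Riemannian metric on $\mathbb{S}^2$ that is invariant under the rotations fixing the poles. Away from the poles it can be written as $g=dx^2+a(x)^2d\theta^2$, where $0<x<L$ is the distance from $N$. The substitution $ds=dx/a$, $\rho=a^2$ gives
\begin{equation}\label{eq-rho}
g=\rho(s)(ds^2+d\theta^2),\qquad s\in\mathbb{R},\qquad |\rho^{(j)}(s)|\leq C_j e^{-2|s|}\quad (j\geq 0).
\end{equation}
The functions $\rho(\pm s+c)$ all define isometric metrics. A \emph{deformation} is a family $(g_t)_{0\leq t\leq 1}$ of metrics of revolution that is continuous in the $C^\infty$ topology. If we put $s=0$ at the middle of the meridian, then $\rho_t(s)$ is continuous in $(t,s)$ and the bounds in \eqref{eq-rho} are uniform in $t$.

The function $u(s)e^{im\theta}$ is an eigenfunction of the Laplacian of $g$ with eigenvalue $\lambda$ exactly when $u$ is a nonzero bounded solution of
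\begin{equation}\label{eq-ode}
-u''+m^2u=\lambda\rho u .
\end{equation}
For an integer $m\geq 0$, let $\Sigma_m(g)$ be the set of these eigenvalues. We call them the eigenvalues of \emph{weight} $m$. The spectrum of $g$ is the union of the sets $\Sigma_m(g)$, and the sequence $(\Sigma_m(g))_{m\geq0}$ is its \emph{equivariant spectrum}.

We are interested in two questions. Is every metric of revolution spectrally rigid, in the sense that a deformation which preserves the spectrum also preserves the isometry class? Does the equivariant spectrum determine the metric? The following are the closest results known to us.
\begin{enumerate}
\item A mirror symmetric surface of revolution, that is, one with $a(L-x)=a(x)$, is determined among such surfaces by its spectrum (Br\"uning and Heintze \cite{BH}).
\item The same is true in a class of real analytic surfaces whose profile has one critical point and whose geodesic flow satisfies nondegeneracy conditions (Zelditch \cite{Ze}).
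\item The equivariant spectrum determines the metric under a single well condition on $1/a^2$ (Dryden, Macedo and Sena-Dias \cite{DMS}). This rests on semiclassical invariants like those of Colin de Verdi\`ere \cite{CdV} and of Guillemin and Wang \cite{GW}.
\item Spherically symmetric manifolds with boundary are spectrally rigid under the Herglotz condition and further conditions on the periodic orbits (de Hoop, Ilmavirta and Katsnelson \cite{HIK}).
\end{enumerate}
To our knowledge, both questions have remained open for general smooth metrics. The lengths of closed geodesics cannot settle them, since the Zoll metrics of revolution form an infinite dimensional family with a common length spectrum. Our first result answers the first question completely.

\begin{theorem}\label{theorem-1}
Let $(g_t)$ be a deformation of metrics of revolution on $\mathbb{S}^2$. If the spectrum of $g_t$, taken as a set, does not depend on $t$, then all the metrics $g_t$ are isometric.
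\end{theorem}

For small $y>0$ the equation $\rho(s)=y$ has two solutions, one near each pole. Let $\alpha(y)$ and $\beta(y)$ be the values of $|\rho'|$ at the solutions near $N$ and near $S$. We say that $g$ has \emph{distinct poles} if $\alpha(y)\neq\beta(y)$ for all sufficiently small $y>0$. Since $|\rho'|=2a^2|a_x|$, this holds whenever $a(x)$ and $a(L-x)$ have different Taylor series at $x=0$. In particular it holds if the Gaussian curvatures at $N$ and $S$ differ. A real analytic metric either has distinct poles or is mirror symmetric. Our second result puts no restriction on the number or the type of the critical points of the profile.

\begin{theorem}\label{theorem-2}
Let $g$ be a metric of revolution that has distinct poles or is mirror symmetric. Let $M$ be a set of positive integers with $\sum_{m\in M}1/m=\infty$. If $\tilde g$ is any metric of revolution with $\Sigma_m(\tilde g)=\Sigma_m(g)$ for all $m\in M$, then $\tilde g$ is isometric to $g$. In particular, this applies to every real analytic $g$.
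\end{theorem}

We do not know whether the hypothesis on $g$ can be removed from Theorem \ref{theorem-2}. The corresponding statement for tori is false, as we show in Proposition \ref{prop-torus}.

The method comes from Le's work on commutants of Toeplitz operators \cite[Propositions 3.2 and 3.6]{Le}, which builds on that of \v{C}u\v{c}kovi\'c and Rao \cite{CR}. There, an identity known at a set of integers is read as the vanishing of an analytic function of polynomial growth in a half-plane. The Blaschke condition extends it to complex values of the index, and it is then evaluated at a negative value, where it has no meaning for the original operators. We apply this to the weight $m$ and evaluate at $m=\pm\frac12$. The result is a product of two entire functions of $\lambda$. The zeros of either factor suffice to recover the metric, and a deformation cannot move a zero from one factor to the other.

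Complex weights go back to Regge \cite{Re}. They have been used for inverse problems with one singular end by Ramm \cite{Ra} and by Daud\'e, Kamran and Nicoleau \cite{DKN}. Gobin, Gr\'ebert, Helffer and Nicoleau \cite{GGHN} recover a radial potential in a ball from a M\"untz set of Dirichlet spectra. The additional difficulty on a closed surface is that the data mix the two poles.

\section{Deforming a metric of revolution}\label{section-2}

We write $W(u,v)=uv'-u'v$. Objects that belong to a second metric $\tilde g$ carry a tilde. We begin with the standard construction of Jost solutions, keeping track of the dependence on $m$.

\begin{lemma}\label{lemma-jost}
For $\Re m>-1$ and $\lambda\in\mathbb{C}$, equation \eqref{eq-ode} has a solution $\phi_m=e^{ms}h$ with $h=1+O(e^{2s})$ and $h'=O(e^{2s})$ as $s\to-\infty$. For each $s$, the values $h(s)$ and $h'(s)$ are analytic in $(m,\lambda)$. Along a deformation they are continuous in $t$, locally uniformly in $(m,\lambda)$. Given $0\leq\mu<1$ and $s_0\in\mathbb{R}$, there is a constant $C$ such that
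\begin{equation}\label{eq-bound}
|h(s)|+|h'(s)|\leq C\exp(C|\lambda|^{1/2})\qquad (s\leq s_0,\ \Re m\geq-\mu).
\end{equation}
\end{lemma}

\begin{proof}
Put $k_m(r)=\int_0^r e^{-2m\tau}d\tau$. We solve
\begin{equation}\label{eq-volterra}
h(s)=1-\lambda\int_{-\infty}^s k_m(s-r)\rho(r)h(r)\,dr
\end{equation}
by iteration. If $\Re m\geq-\mu$, then $|k_m|\leq k_{-\mu}$ on $[0,\infty)$. Also $\rho(r)\leq C_0e^{2r}$, and
\begin{equation*}
\int_{-\infty}^s k_{-\mu}(s-r)e^{2jr}dr=\frac{e^{2js}}{4j(j-\mu)}\qquad(j\geq1).
\end{equation*}
So the $n$th term of the iteration is at most
\begin{equation*}
\frac{(C_0|\lambda|e^{2s}/4)^n}{n!\,(1-\mu)\cdots(n-\mu)}
\end{equation*}
in absolute value. The statements about $h$ follow by summation and dominated convergence. Those about $h'$ follow from
\begin{equation}\label{eq-derivative}
h'(s)=-\lambda\int_{-\infty}^s e^{-2m(s-r)}\rho(r)h(r)\,dr .
\end{equation}
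Finally, $h''+2mh'=-\lambda\rho h$, which is \eqref{eq-ode} for $e^{ms}h$.
\end{proof}

Applying the lemma to $\rho(-s)$, we get a solution $\psi_m$ of \eqref{eq-ode} that behaves like $e^{-ms}$ as $s\to+\infty$. Define
\begin{align*}
d(m,\lambda)&=W(\psi_m,\phi_m) &&(\Re m>-1),\\
b(m,\lambda)&=W(\psi_{-m},\phi_m) &&(|\Re m|<1).
\end{align*}
By \eqref{eq-bound}, both are entire functions of $\lambda$ of order at most $\frac12$. Replacing $\rho(s)$ by $\rho(s-c)$ leaves $d$ unchanged and multiplies $b$ by $e^{2mc}$. Replacing $\rho(s)$ by $\rho(-s)$ leaves $d$ unchanged and turns $b(m,\lambda)$ into $b(-m,\lambda)$.

For $|\Re m|<1$, the behavior at infinity gives $W(\phi_{-m},\phi_m)=W(\psi_m,\psi_{-m})=2m$. The Pl\"ucker relation among the Wronskians of the four solutions therefore reads
\begin{equation}\label{eq-plucker}
b(m,\lambda)\,b(-m,\lambda)=d(m,\lambda)\,d(-m,\lambda)+4m^2 .
\end{equation}

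The next proposition passes from positive integer weights to complex ones.

\begin{proposition}\label{prop-blaschke}
Suppose $\Sigma_m(\tilde g)=\Sigma_m(g)$ for all $m$ in a set $M$ of positive integers with $\sum_{m\in M}1/m=\infty$. Then $\tilde d(m,\lambda)=d(m,\lambda)$ for all $\Re m>-1$ and $\lambda\in\mathbb{C}$. Consequently,
\begin{equation}\label{eq-product}
\tilde b(\tfrac12,\lambda)\,\tilde b(-\tfrac12,\lambda)=b(\tfrac12,\lambda)\,b(-\tfrac12,\lambda).
\end{equation}
\end{proposition}

\begin{proof}
Let $m$ be a positive integer. Up to constant multiples, $\phi_m$ is the only solution bounded at $-\infty$, and $\psi_m$ is the only one bounded at $+\infty$. So the zeros of $d(m,\cdot)$ are the points of $\Sigma_m(g)$. At such a zero, $\phi_m$ and $\psi_m$ are real and proportional, and Green's formula gives $\partial_\lambda d=-\int\rho\,\phi_m\psi_m\,ds\neq0$. Thus the zeros are simple. Since $d(m,0)=2m$, Hadamard's theorem yields
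\begin{equation*}
d(m,\lambda)=2m\prod_{\nu\in\Sigma_m(g)}(1-\lambda/\nu).
\end{equation*}
Hence $\tilde d(m,\lambda)=d(m,\lambda)$ for $m\in M$.

Now fix $\lambda$. Computing the Wronskians at $s=0$ and using \eqref{eq-bound}, we see that $(\tilde d(m,\lambda)-d(m,\lambda))/(1+m)$ is bounded and analytic in $\Re m>0$. Its zeros include $M$, so they violate the Blaschke condition, and the function vanishes identically (see \cite[Proposition 3.2]{Le}). By analytic continuation, $\tilde d=d$ for $\Re m>-1$. Then \eqref{eq-product} follows from \eqref{eq-plucker}.
\end{proof}

We need Krein's uniqueness theorem for strings \cite{KK,KW}, in the following form. Let $0<\ell\leq\infty$, and let $w$ be positive and locally integrable on $[0,\ell)$. Let $v_0$ and $v_1$ be the solutions of $-v''=\lambda wv$ with initial data $(1,0)$ and $(0,1)$ at $\xi=0$. Then the \emph{Weyl function}
\begin{equation*}
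q(\lambda)=\lim_{\xi\to\ell}v_1(\xi)/v_0(\xi)
\end{equation*}
exists and is analytic on $\mathbb{C}\setminus[0,\infty)$. It is positive for $\lambda<0$, it has nonnegative imaginary part in the upper half-plane, and it determines $w$ almost everywhere.

\begin{lemma}\label{lemma-string}
The functions $b(\pm\frac12,\cdot)$ are not identically zero and have only simple zeros. If $\tilde d(\frac12,\cdot)=d(\frac12,\cdot)$, and if $\tilde b(\frac12,\cdot)$ and $b(\frac12,\cdot)$ have the same zeros, then $\tilde\rho$ is a translate of $\rho$.
\end{lemma}

\begin{proof}
Take $m=\frac12$ and substitute $\xi=e^{-s}$, $u=e^{s/2}v$. Equation \eqref{eq-ode} becomes
\begin{equation*}
-\frac{d^2v}{d\xi^2}=\lambda wv,\qquad w(\xi)=\xi^{-2}\rho(-\log\xi),\qquad 0<\xi<\infty,
\end{equation*}
and $w$ is bounded near $0$. The solutions $\psi_{-1/2}$ and $\psi_{1/2}$ correspond to $v_0$ and $v_1$. Any solution of \eqref{eq-ode} satisfies
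\begin{equation*}
u=W(u,\phi_{1/2})\,\phi_{-1/2}-W(u,\phi_{-1/2})\,\phi_{1/2},
\end{equation*}
and $\phi_{1/2}/\phi_{-1/2}\to0$ as $s\to-\infty$. The functions $d(\frac12,\cdot)$ and $b(\frac12,\cdot)$ have no common zero, because $\psi_{1/2}$ and $\psi_{-1/2}$ are linearly independent. Since $q(\lambda)$ is finite for $\lambda<0$, it follows that $b(\frac12,\lambda)\neq0$ there and that
\begin{equation*}
q(\lambda)=d(\tfrac12,\lambda)/b(\tfrac12,\lambda).
\end{equation*}
A real meromorphic function with nonnegative imaginary part in the upper half-plane has only simple poles. So the zeros of $b(\frac12,\cdot)$ are simple. The same argument for $\rho(-s)$ deals with $b(-\frac12,\cdot)$.

Under the hypotheses of the second statement, Hadamard's theorem gives $\tilde b(\frac12,\cdot)=Cb(\frac12,\cdot)$. We have $C>0$ because both Weyl functions are positive for $\lambda<0$. After translating $\rho$ we may assume that $C=1$. Then $\tilde q=q$, so $\tilde w=w$ and $\tilde\rho=\rho$.
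\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-1}]
Fix $m\geq1$ and $k\geq 1$. By the min-max principle, the $k$th eigenvalue of weight $m$ is a continuous function of $t$. Its values lie in the spectrum of $g_0$, which is countable, so it is constant. Therefore $\Sigma_m(g_t)=\Sigma_m(g_0)$ for every $m\geq1$. By Proposition \ref{prop-blaschke}, neither $d_t(\frac12,\cdot)$ nor the product $b_t(\frac12,\cdot)\,b_t(-\frac12,\cdot)$ depends on $t$.

Let $Z$ be the zero set of this product. It is discrete by Lemma \ref{lemma-string}, and it contains the zeros of every $b_t(\frac12,\cdot)$. Take $z\in Z$ and a closed disk centered at $z$ that contains no other point of $Z$. On its boundary, $b_t(\frac12,\cdot)$ has no zeros and depends continuously on $t$. By the argument principle, the order of $b_t(\frac12,\cdot)$ at $z$ is independent of $t$. Thus $b_t(\frac12,\cdot)$ and $b_0(\frac12,\cdot)$ have the same zeros. Lemma \ref{lemma-string} shows that $\rho_t$ is a translate of $\rho_0$.
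\end{proof}

\section{Recovering a metric from its equivariant spectrum}\label{section-3}

Without a deformation, we need another reason why the zeros cannot be shared differently between the two factors in \eqref{eq-product}. We first use large real weights to show that the two metrics agree near the poles. We then use imaginary weights to show that they agree everywhere. Theorem \ref{theorem-2} is proved after these two steps.

The first step is an elementary derivation of the semiclassical invariants used in \cite{CdV,GW,DMS}.

\begin{lemma}\label{lemma-wkb}
Fix $\tau>0$. Put $\omega=\sqrt{1+\tau\rho}$ and $\lambda=-\tau m^2$. As $m\to+\infty$,
\begin{equation}\label{eq-phi}
\log\phi_m(s)=ms+m\int_{-\infty}^s(\omega-1)\,dr+O(1),
\end{equation}
and
\begin{equation}\label{eq-d}
\log\frac{d(m,\lambda)}{2m}=m\int_{\mathbb{R}}(\omega-1)\,ds+\frac{\tau^2}{32m}\int_{\mathbb{R}}\frac{(\rho')^2}{(1+\tau\rho)^{5/2}}\,ds+O(m^{-2}).
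\end{equation}
\end{lemma}

\begin{proof}
Since $\lambda<0$, equations \eqref{eq-volterra} and \eqref{eq-derivative} give $h\geq1$ and $h'\geq0$. Since $k_m\leq1/(2m)$, Gronwall's inequality shows that $h$ is bounded on $\mathbb{R}$. Then $h'\to0$ at $+\infty$, and computing the Wronskian there gives $d=2m\,h(+\infty)$.

The function $Y=\phi_m'/\phi_m$ satisfies $Y\geq m$, $Y'+Y^2=m^2\omega^2$ and $Y(-\infty)=m$. Put
\begin{equation*}
Y_0=m\omega-\frac{\omega'}{2\omega}+\frac1m\Big(\frac{\omega''}{4\omega^2}-\frac{3(\omega')^2}{8\omega^3}\Big).
\end{equation*}
By direct computation and \eqref{eq-rho}, $R=Y_0'+Y_0^2-m^2\omega^2$ is $O(m^{-1}e^{-2|s|})$. The difference $\eta=Y-Y_0$ vanishes at $-\infty$ and solves $\eta'+(Y+Y_0)\eta=-R$. For large $m$ we have $Y+Y_0\geq m$, and hence
\begin{equation*}
\int_{\mathbb{R}}|\eta|\,ds\leq\frac1m\int_{\mathbb{R}}|R|\,ds=O(m^{-2}).
\end{equation*}
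Now $\log h(s)=\int_{-\infty}^s(Y-m)\,dr$, which gives \eqref{eq-phi}. Over the whole line, $\omega'/\omega$ has integral zero. After an integration by parts, the last term of $Y_0$ has integral $\frac{1}{8m}\int(\omega')^2\omega^{-3}ds$. Since $\omega'=\tau\rho'/(2\omega)$, we obtain \eqref{eq-d}.
\end{proof}

We call two functions \emph{equimeasurable} if they carry Lebesgue measure to the same measure on $(0,\infty)$. By the Weierstrass theorem, two bounded, positive, integrable functions are equimeasurable if their $n$th powers have the same integral for every $n\geq1$.

\begin{lemma}\label{lemma-tails}
Suppose $\tilde d=d$. Then $\rho$ and $\tilde\rho$ are equimeasurable. If $g$ has distinct poles, then after replacing $\tilde\rho(s)$ by a suitable $\tilde\rho(\pm s+c)$, the difference $\tilde\rho-\rho$ has compact support.
\end{lemma}

\begin{proof}
The two integrals in \eqref{eq-d} are the same for $\rho$ and $\tilde\rho$. Expanding them in powers of $\tau$, we find that the moments $\int\rho^n ds$ for $n\geq1$ and $\int\rho^n(\rho')^2ds$ for $n\geq0$ are the same as well. So the images under $\rho$ of the measures $ds$ and $(\rho')^2ds$ coincide with the corresponding images for $\tilde\rho$. Comparing their densities at small $y>0$ gives
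\begin{equation*}
\frac1\alpha+\frac1\beta=\frac1{\tilde\alpha}+\frac1{\tilde\beta},\qquad \alpha+\beta=\tilde\alpha+\tilde\beta .
\end{equation*}
Hence $\{\tilde\alpha(y),\tilde\beta(y)\}=\{\alpha(y),\beta(y)\}$ for every small $y$.

If $g$ has distinct poles, then $\alpha-\beta$ and $\tilde\alpha-\tilde\beta$ have constant signs on some interval $(0,y_0)$. After a reflection, if necessary, we have $\tilde\alpha=\alpha$ and $\tilde\beta=\beta$ there. Near $-\infty$, both $\rho$ and $\tilde\rho$ solve the autonomous equation $f'=\alpha(f)$. We may therefore translate $\tilde\rho$ so that they agree near $-\infty$. In the same way, $\tilde\rho(s)=\rho(s-c)$ near $+\infty$ for some $c$. For small $y$, the intervals $\{\rho>y\}$ and $\{\tilde\rho>y\}$ have the same left endpoint and the same length. Thus $c=0$.
\end{proof}

We next bound the Jost solutions for imaginary weights. Write $r_+=\max\{r,0\}$.

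\begin{lemma}\label{lemma-imaginary}
Fix a real $p\neq0$ and $s_0\in\mathbb{R}$. Let $m=i\kappa p$ and $\lambda=-\kappa^2$. Then
\begin{equation*}
\limsup_{\kappa\to+\infty}\frac1\kappa\log\sup_{s\leq s_0}|\phi_m(s)|\leq\int_{-\infty}^{s_0}\sqrt{(\rho-p^2)_+}\,ds .
\end{equation*}
\end{lemma}

\begin{proof}
The function $u=\phi_m$ solves $u''=\kappa^2Vu$ with $V=\rho-p^2$. For $0<\varepsilon<p^2/2$ put
\begin{equation*}
\sigma=\max\{|V|,\varepsilon\}^{1/2},\qquad E=\sigma|u|^2+\frac{|u'|^2}{\kappa^2\sigma}.
\end{equation*}
Then $E(-\infty)=2|p|$. Using $2|u||u'|\leq\kappa E$, we get
\begin{equation*}
E'\leq\Big(\frac{|\sigma'|}{\sigma}+\kappa\Big|\sigma+\frac V\sigma\Big|\Big)E
\end{equation*}
almost everywhere. The function $|\sigma'|/\sigma$ is integrable and does not depend on $\kappa$. Where $|V|\geq\varepsilon$ we have $|\sigma+V/\sigma|=2\sqrt{V_+}$. Elsewhere $|\sigma+V/\sigma|\leq2\sqrt\varepsilon$, and such points lie in the bounded set $\{\rho>p^2/2\}$. Therefore, for $s\leq s_0$,
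\begin{equation*}
|u(s)|^2\leq C_\varepsilon\exp\Big(2\kappa\int_{-\infty}^{s_0}\sqrt{V_+}\,ds+C\kappa\sqrt\varepsilon\Big),
\end{equation*}
where $C$ does not depend on $\varepsilon$. Let $\kappa\to\infty$ and then $\varepsilon\to0$.
\end{proof}

The matching lower bound will come from Simon's local Borg--Marchenko theorem \cite{Si}. For a bounded real potential $Q$ on $[0,\infty)$ and large $\kappa$, let $\mathfrak{m}(\kappa)=v'(0)/v(0)$, where $v$ is the square integrable solution of $-v''+Qv=-\kappa^2v$. The theorem says that if two such potentials satisfy $\tilde{\mathfrak{m}}(\kappa)-\mathfrak{m}(\kappa)=O(e^{-2\varepsilon\kappa})$ as $\kappa\to+\infty$, then they agree almost everywhere on $[0,\varepsilon]$.

\begin{proposition}\label{prop-middle}
Suppose that $\tilde d=d$ and that $\tilde\rho-\rho$ is nonzero and has compact support. Let $[s_1,s_2]$ be the smallest interval containing the support. Then the restrictions of $\rho$ to $(-\infty,s_1)$ and to $(s_2,\infty)$ are equimeasurable.
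\end{proposition}

\begin{proof}
For $\lambda=-\kappa^2$ and $\Re m\geq0$, define
\begin{equation*}
F_\kappa(m)=W(\phi_m,\tilde\phi_m)(s_2),\qquad G_\kappa(m)=W(\psi_m,\tilde\psi_m)(s_1).
\end{equation*}
Since $\tilde\phi_m=\phi_m$ to the left of $s_1$, we have
\begin{equation}\label{eq-F}
F_\kappa(m)=\kappa^2\int_{s_1}^{s_2}(\tilde\rho-\rho)\,\phi_m\tilde\phi_m\,ds .
\end{equation}
The reflection $s\mapsto-s$ interchanges $F_\kappa$ and $-G_\kappa$. For real $p$ put
\begin{equation*}
A(p)=\int_{-\infty}^{s_2}\sqrt{(\rho-p^2)_+}\,ds,\qquad B(p)=\int_{s_1}^{\infty}\sqrt{(\rho-p^2)_+}\,ds .
\end{equation*}
These functions are bounded and continuous. By Lemma \ref{lemma-tails}, $\rho$ and $\tilde\rho$ are equimeasurable on $\mathbb{R}$. They agree outside $[s_1,s_2]$, so they are also equimeasurable on $(-\infty,s_2)$ and on $(s_1,\infty)$. In particular, $\tilde\rho$ gives the same functions $A$ and $B$. We will show that $A=B$ by estimating
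\begin{equation*}
\gamma=\limsup_{\kappa\to+\infty}\frac1\kappa\log\big|e^{-2\kappa s_2}F_\kappa(\kappa)\big|
\end{equation*}
from above and from below.

We start with the upper bound. Let $m\neq0$ be purely imaginary. On $[s_2,\infty)$ we have $\tilde\psi_{\pm m}=\psi_{\pm m}$, and so
\begin{equation*}
W(\psi_m,\tilde\phi_m-\phi_m)=\tilde d-d=0 .
\end{equation*}
Thus $\tilde\phi_m-\phi_m=c\,\psi_m$ on this half-line for some constant $c$. Taking the Wronskian with $\psi_{-m}$ gives $\tilde b(m,\lambda)-b(m,\lambda)=-2mc$. Hence
\begin{equation*}
F_\kappa(m)=-c\,d(m,\lambda)=\frac{d(m,\lambda)}{2m}\big(\tilde b(m,\lambda)-b(m,\lambda)\big).
\end{equation*}
By reflection,
\begin{equation*}
G_\kappa(m)=-\frac{d(m,\lambda)}{2m}\big(\tilde b(-m,\lambda)-b(-m,\lambda)\big).
\end{equation*}
As $\lambda$ is real and $-m=\bar m$, the two expressions in parentheses are complex conjugates. So $|F_\kappa|=|G_\kappa|$ on the imaginary axis. Applying Lemma \ref{lemma-imaginary} to \eqref{eq-F} and to its reflection, we obtain
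\begin{equation}\label{eq-min}
\limsup_{\kappa\to+\infty}\frac1\kappa\log|F_\kappa(i\kappa p)|\leq2\min\{A(p),B(p)\}\qquad(p\neq0).
\end{equation}

By \eqref{eq-bound} and \eqref{eq-F}, the function $e^{-2ms_2}F_\kappa(m)$ is analytic in a neighborhood of the half-plane $\Re m\geq0$. On that half-plane it is bounded by $e^{C\kappa}$ for $\kappa\geq1$. The Poisson inequality at the point $m=\kappa$ gives
\begin{equation*}
\log\big|e^{-2\kappa s_2}F_\kappa(\kappa)\big|\leq\frac1\pi\int_{\mathbb{R}}\frac{\log|F_\kappa(i\kappa p)|}{1+p^2}\,dp .
\end{equation*}
After division by $\kappa$, the numerator is at most $C$. Fatou's lemma and \eqref{eq-min} therefore yield
\begin{equation}\label{eq-upper}
\gamma\leq\frac2\pi\int_{\mathbb{R}}\frac{\min\{A(p),B(p)\}}{1+p^2}\,dp .
\end{equation}

For the lower bound take $m=\kappa$. Put $\omega=\sqrt{1+\rho}$ and $Y=\phi_m'/\phi_m$, so that $F_\kappa(\kappa)=\phi_m\tilde\phi_m(\tilde Y-Y)$ at $s_2$. We claim that
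\begin{equation}\label{eq-claim}
\limsup_{\kappa\to+\infty}\frac1\kappa\log|\tilde Y(s_2)-Y(s_2)|\geq0 .
\end{equation}
The Liouville substitution $\xi=\int_s^{s_2}\omega\,dr$, $v=\omega^{1/2}\phi_m$ turns \eqref{eq-ode} on $(-\infty,s_2]$ into
\begin{equation*}
-v_{\xi\xi}+Qv=-\kappa^2v\quad(\xi\geq0),\qquad Q=\frac{(\omega^{1/2})_{\xi\xi}}{\omega^{1/2}} .
\end{equation*}
Here $Q$ is bounded and does not depend on $\kappa$, and $v$ is square integrable. So
\begin{equation*}
\mathfrak{m}(\kappa)=-\frac1\omega\Big(Y+\frac{\omega'}{2\omega}\Big)\Big|_{s=s_2}.
\end{equation*}
The functions $\omega$ and $\tilde\omega$ have the same value and the same derivative at $s_2$. If \eqref{eq-claim} failed, Simon's theorem would give $\tilde Q=Q$ on some interval $[0,\varepsilon]$. As functions of $\xi$, both $\omega^{1/2}$ and $\tilde\omega^{1/2}$ would then solve $f_{\xi\xi}=Qf$ on this interval with the same initial data, so they would coincide. Since $s=s_2-\int_0^\xi d\xi/\omega$, we would get $\tilde\rho=\rho$ in a neighborhood of $s_2$. This contradicts the choice of $s_2$, and \eqref{eq-claim} is proved.

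Combining \eqref{eq-claim} with \eqref{eq-phi} for $\tau=1$, we get
\begin{equation}\label{eq-lower}
\gamma\geq2\int_{-\infty}^{s_2}\big(\sqrt{1+\rho}-1\big)\,ds=\frac2\pi\int_{\mathbb{R}}\frac{A(p)}{1+p^2}\,dp .
\end{equation}
The equality here follows from the formula
\begin{equation*}
\frac1\pi\int_{\mathbb{R}}\frac{\sqrt{(y-p^2)_+}}{1+p^2}\,dp=\sqrt{1+y}-1\qquad(y\geq0).
\end{equation*}

By \eqref{eq-upper}, \eqref{eq-lower} and continuity, $A\leq B$ everywhere. The reflected argument gives $B\leq A$. Removing the common contribution of $[s_1,s_2]$, we conclude that
\begin{equation*}
\int_{-\infty}^{s_1}\sqrt{(\rho-p^2)_+}\,ds=\int_{s_2}^{\infty}\sqrt{(\rho-p^2)_+}\,ds\qquad(p\in\mathbb{R}).
\end{equation*}
Multiply by $p^{2n}$ and integrate in $p$. This shows that $\rho^{n+1}$ has the same integral over the two half-lines for every $n\geq0$, which proves the proposition.
\end{proof}

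\begin{proof}[Proof of Theorem \ref{theorem-2}]
By Proposition \ref{prop-blaschke} we have $\tilde d=d$, and \eqref{eq-product} holds.

Suppose first that $g$ is mirror symmetric. We may take $\rho$ to be even, and then $b(-\frac12,\cdot)=b(\frac12,\cdot)$. So
\begin{equation*}
\tilde b(\tfrac12,\lambda)\,\tilde b(-\tfrac12,\lambda)=b(\tfrac12,\lambda)^2 .
\end{equation*}
By Lemma \ref{lemma-string}, every zero of the right side is double, while each factor on the left has only simple zeros. Hence $\tilde b(\frac12,\cdot)$ and $b(\frac12,\cdot)$ have the same zeros. By the same lemma, $\tilde\rho$ is a translate of $\rho$.

Now suppose that $g$ has distinct poles. By Lemma \ref{lemma-tails} we may assume that $\tilde\rho-\rho$ has compact support. If it were nonzero, the two restrictions of $\rho$ in Proposition \ref{prop-middle} would be equimeasurable. At small $y>0$, their image measures have densities $1/\alpha(y)$ and $1/\beta(y)$. We would get $\alpha=\beta$ near $0$, a contradiction. Thus $\tilde\rho=\rho$.
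\end{proof}

The poles play an essential part in Theorem \ref{theorem-2}. The following example shows what can happen without them. It uses a classical trace identity (see \cite{Ho}).

\begin{proposition}\label{prop-torus}
There are two smooth metrics of the form $\rho(s)(ds^2+d\theta^2)$ on the torus $(\mathbb{R}/6\mathbb{Z})\times(\mathbb{R}/2\pi\mathbb{Z})$ that are not isometric but have the same eigenvalues, with multiplicities, in every weight.
\end{proposition}

\begin{proof}
Choose a smooth function $\chi\geq0$ whose support is an interval contained in $(0,1)$ and which is not symmetric about any point. On $[0,6]$ put
\begin{align*}
\rho(s)&=1+\chi(s)+\chi(s-1)+\chi(s-3),\\
\tilde\rho(s)&=1+\chi(s-2)+\chi(s-4)+\chi(s-5).
\end{align*}
Let $U,V\in SL_2(\mathbb{C})$ be the transfer matrices of \eqref{eq-ode} across $[0,1]$ for the functions $1+\chi$ and $1$. The two monodromy matrices are $V^2UVU^2$ and $U^2VUV^2$.

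The trace of a word in $U$ and $V$ is a polynomial in $\operatorname{tr}U$, $\operatorname{tr}V$ and $\operatorname{tr}UV$. These three numbers do not change when $U$ and $V$ are transposed. So a word and its reverse have the same trace. The eigenvalues of weight $m$, counted with multiplicity, are the zeros in $\lambda$ of the trace of the monodromy minus $2$. They are therefore the same for the two metrics.

An isometry between them would be a conformal map of the flat torus, hence a Euclidean motion. It would give $\tilde\rho(s)=\rho(\pm s+c)$. The minus sign is impossible because $\chi$ is not symmetric. The plus sign is impossible because $\{2,4,5\}$ is not a translate of $\{0,1,3\}$ modulo $6$.
\end{proof}

\begin{remark}
The proof of Theorem \ref{theorem-1} uses only that the eigenvalues of weight $m$ stay fixed for all $m$ in some set with $\sum1/m=\infty$. The theorem says nothing about deformations that break the rotational symmetry.
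\end{remark}

\begin{remark}
With only one pole, no product has to be split. Consider $-\Delta u=\lambda w(|x|)u$ in the unit ball of $\mathbb{R}^n$, with Dirichlet boundary conditions, where $w$ is positive, bounded and measurable. Put $\rho(s)=e^{2s}w(e^s)$ for $s\leq0$. The eigenvalues belonging to spherical harmonics of degree $k$ are the zeros in $\lambda$ of $\phi_m(0)$, where $m=k+(n-2)/2$.

Lemma \ref{lemma-jost} uses only the bound $\rho\leq C_0e^{2s}$. So, as in Proposition \ref{prop-blaschke}, these eigenvalues determine $\phi_{1/2}(0)$ and $\phi_{-1/2}(0)$. The substitution $\xi=e^s$, $v=e^{s/2}u$ in \eqref{eq-ode} shows that their quotient is the Weyl function of the string of length $1$ with density $w$. Hence they determine $w$. It follows that a family of such densities which is continuous in $L^\infty$ and has constant spectrum is constant. For the disk this is the kind of rigidity studied in \cite{HIK}, here without the Herglotz condition or any smoothness.
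\end{remark}

\end{document}
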